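\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\vphi}{\varphi}
\newcommand{\out}{\textup{Out}(F_r)}
\newcommand{\G}{\Gamma}
\newcommand{\IW}{\mathcal{IW}}
\newcommand{\mS}{\mathcal{S}}

\begin{document}

\title[Ideal Whitehead graphs of fully irreducibles]{Ideal Whitehead graphs of ageometric fully irreducibles: classification and double exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Masur and Smillie determined which singularity data occur for pseudo-Anosov mapping classes. For a fully irreducible element of $\out$ the corresponding invariant is a finite graph, the ideal Whitehead graph of Handel and Mosher. We determine, in every rank $r\ge3$, which graphs occur for ageometric fully irreducibles. Every graph permitted by the index inequality occurs, apart from $\binom r2-1$ explicit graphs in rank $r$ and one further graph in rank $3$. Each graph that occurs does so for doubly exponentially many (in $L$) conjugacy classes with $\log\lambda\le L$, with exactly one exception: the pentagon in rank $3$. We also prove that the ideal Whitehead graph of a parageometric fully irreducible has more vertices than edges.
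\end{abstract}

\maketitle

\section{Introduction}

The invariant foliations of a pseudo-Anosov homeomorphism of a closed surface of genus $g$ have singularities with $k_1,\dots,k_m\ge3$ prongs, where
\[
\sum_j (k_j-2)=4g-4.
\]
Masur and Smillie \cite{MS93} proved that, with a few exceptions in low genus, every such list occurs. These lists index the strata of the Teichm\"uller flow. Eskin, Mirzakhani, and Rafi \cite{EMR} counted the closed geodesics in each stratum, refining the count of \cite{EM11}.

In $\out$ the role of pseudo-Anosovs is played by the \emph{fully irreducible} elements, those with no periodic conjugacy class of nontrivial proper free factors. To a fully irreducible $\vphi$ that is \emph{nongeometric}, i.e.\ not induced by a surface homeomorphism, Handel and Mosher \cite{HM11} associate the \emph{ideal Whitehead graph} $\IW(\vphi)$. It has a component for each singularity of the attracting lamination, a vertex for each prong, and an edge for each leaf joining two prongs. On a surface the components would be circles, so the graph would only record the list $k_1,\dots,k_m$. In $\out$ it is a much finer conjugacy invariant. The Masur--Smillie problem therefore becomes: \emph{which graphs are ideal Whitehead graphs in rank $r$?} This problem goes back to \cite{HM11} and is the subject of a series of papers by Pfaff \cite{PfI,PfII,PfIII,PfIV}.

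Call a nonempty finite simple graph $W$ a \emph{singularity graph} if each of its components has at least three vertices. If the components have $k_1,\dots,k_m$ vertices, put
\[
\kappa(W)=\sum_j(k_j-2).
\]
Every ideal Whitehead graph is a singularity graph, and the index inequality of \cite{GJLL} says that $\kappa(\IW(\vphi))\le 2r-2$. A nongeometric fully irreducible is \emph{parageometric} if equality holds and \emph{ageometric} otherwise. The ageometric case is the generic one for random walks \cite{KMPT}.

We solve the problem for ageometric fully irreducibles. The answer involves two kinds of graphs. The \emph{windmill} $W(\ell,s,t)$ is obtained by attaching to a single vertex $\ell$ edges, $s$ paths of length two (each by an endpoint), and $t$ triangles. The \emph{bull} is a triangle with a pendant edge at each of two of its vertices. Call $W$ \emph{exceptional} if it is the bull, a windmill with $\ell\ge4$, or a windmill with $\ell=2$ and $t\ge1$.

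\begin{thm}\label{thm:main}
Let $r\ge3$ and let $W$ be a singularity graph. There is an ageometric fully irreducible $\vphi\in\out$ with $\IW(\vphi)\cong W$ if and only if either
\begin{enumerate}
\item $\kappa(W)\le 2r-4$, or
\item $\kappa(W)=2r-3$ and $W$ is not exceptional.
\end{enumerate}
\end{thm}

In particular, every singularity graph is an ideal Whitehead graph in all sufficiently large ranks. In rank $r$ the theorem excludes exactly $\binom r2-1$ windmills, and for $r=3$ also the bull. All of these have cut vertices. So every singularity graph satisfying the lone axis criterion of Mosher and Pfaff \cite{MP16}, namely $\kappa=2r-3$ and no cut vertex, does occur.

The second result counts closed geodesics in each of these ``strata''. Kapovich and Pfaff \cite{KP} proved that the number of conjugacy classes of fully irreducibles whose stretch factor satisfies $\log\lambda(\vphi)\le L$ is doubly exponential in $L$. Let $\mathfrak N_{r,W}(L)$ be the number of those classes that are ageometric with ideal Whitehead graph $W$.

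\begin{thm}\label{thm:count}
Let $r\ge3$ and let $W$ satisfy (1) or (2) of Theorem~\ref{thm:main}. Unless $r=3$ and $W$ is the pentagon, there are $a,b,c>1$ such that
\[
c^{e^L}\le \mathfrak N_{r,W}(L)\le a^{b^L}
\]
for all large $L$. For the pentagon in rank $3$, the function $\mathfrak N_{3,W}(L)$ grows at most exponentially.
\end{thm}

The flexibility in Theorem~\ref{thm:main} disappears in the boundary case $\kappa=2r-2$.

\begin{thm}\label{thm:para}
If $\vphi\in\out$ is parageometric, then $\IW(\vphi)$ has more vertices than edges.
\end{thm}

Together, Theorems~\ref{thm:main} and~\ref{thm:para} determine all the ranks in which a graph with at least as many edges as vertices occurs. This covers every connected graph other than a tree. We do not determine which of the graphs allowed by Theorem~\ref{thm:para} occur for parageometric elements.

\subsection{Proof difficulties, ideas, and sketch}

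To realize $W$ one needs a train track map that mixes all the edges and has no periodic Nielsen paths, but takes only the turns prescribed by $W$. For sparse $W$ these requirements compete.

We label the directions of a graph $\G$ by the vertices of $W$ and consider the monoid of all maps that respect the labels and take only prescribed turns. Proposition~\ref{prop:criterion} shows that the desired properties may be verified one at a time, on different elements of this monoid. The main idea is then to look for a subgraph of $\G$ in which a path taking only prescribed turns can reach every edge in both directions. The ends of the remaining edges slide freely over such a subgraph, and these slides supply all the elements we need. The subgraph is grown from a seed with two or three edges. When $\kappa(W)\le2r-4$ there is always a seed. When $\kappa(W)=2r-3$ there is one as soon as $W$ contains a $4$-cycle or two disjoint paths of length two.

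This leaves the windmills, the pentagon, and the bull. For each of them we either give a direct construction or find a quantity that is preserved along Stallings fold sequences and forbids realization.

\subsection{Related results}

Pfaff showed that exactly $18$ of the $21$ connected five-vertex graphs occur in rank $3$ \cite{PfI,PfIII}. In each rank she showed that the star on $2r-1$ vertices does not occur \cite{PfI} and that the complete graph does \cite{PfII}, and she constructed further examples, including ones with cut vertices \cite{PfIV}. The union of $2r-3$ triangles is realized in \cite{AKP}. The lower bound of \cite{KP} is proved for the complete bipartite graph $K_{r,r-1}$. Coulbois and Lustig \cite{CLb} realized every list $k_1,\dots,k_m$ with $\sum(k_j-2)\le2r-3$, without prescribing the graph.

We use several ideas from these papers. Our label-preserving maps refine the gate structure morphisms of Coulbois and Lustig, and excluding Nielsen paths by a ``legalizing'' map is their idea \cite{CLa,CLb}. The moves in \S\ref{s:obstructions} are a form of Pfaff's ideal decomposition diagrams \cite{PfI}. Obtaining double exponential growth by sliding one edge along a long word comes from \cite{KP}. Since our automorphisms need not have lone axes, we separate conjugacy classes by weak proper discontinuity, in the spirit of Hull and Kapovich \cite{HK}.

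\section{Definitions and Background}

\subsection{Train track maps}

A \emph{graph map} sends vertices to vertices and edges to nontrivial edge paths. We identify an oriented edge $e$ with its initial \emph{direction} and write $\bar e$ for its reverse. The first edge of $g(e)$ is $Dg(e)$. We say $g$ sends $e$ \emph{over} $e'$ if $g(e)$ contains $e'$ or $\bar e'$. A \emph{turn} is an unordered pair of directions at a vertex, and a path $e_1\cdots e_n$ \emph{takes} the turns $\{\bar e_i,e_{i+1}\}$. A homotopy equivalence to a finite graph without valence one vertices is onto.

A graph map $g\colon\G\to\G$ that is a homotopy equivalence is a \emph{train track map} if all the paths $g^k(e)$ are reduced. A turn is \emph{illegal} if some $Dg^k$ identifies its two directions, and a path is \emph{legal} if it takes no illegal turn. We call $g$ \emph{positive} if it sends every edge over every edge, and \emph{primitive} if some power of it is positive. A primitive train track map is always taken to stretch its Perron--Frobenius eigenmetric uniformly. The stretch factor $\lambda$ is at most $\max_e|g(e)|$, where $|\cdot|$ counts edges. Train track representatives of fully irreducibles exist and are primitive \cite{BH92}.

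We use bounded cancellation \cite{Coo} in the following form. Let $g$ be a graph map and a homotopy equivalence. There is a constant $C$ such that, if $\bar\alpha\beta$, $g(\alpha)$, and $g(\beta)$ are reduced, then $g(\alpha)$ and $g(\beta)$ share at most $C$ initial edges.

\subsection{Periodic Nielsen paths}

A \emph{periodic Nielsen path} (PNP) is a nontrivial reduced path that some power of $g$ fixes up to homotopy rel endpoints. We only need the following consequence of \cite[Lemma 3.4]{BH92}.

\begin{prop}\label{prop:PNP}
If a primitive train track map $g$ has a PNP, then there are $k\ge1$ and nontrivial legal paths $\rho_1,\rho_2,\tau$ such that $\rho_1,\rho_2$ leave a common vertex in different directions and $g^k(\rho_i)=\tau\rho_i$ for $i=1,2$. The paths $\rho_i$ may end inside edges.
\end{prop}

A fully irreducible is ageometric if and only if some positive power has a PNP-free train track representative. The power can be chosen to depend only on $r$; see \cite{BF94,FH11} and \cite[\S2]{MP16}.

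\subsection{Whitehead graphs}

The \emph{local Whitehead graph} $LW(g,v)$ has the directions at $v$ as vertices, and the turns at $v$ taken by the paths $g^k(e)$ as edges. For a periodic vertex $v$, the \emph{stable Whitehead graph} $SW(g,v)$ is the subgraph spanned by the periodic directions. If $g$ represents a fully irreducible $\vphi$, these graphs are connected \cite{BFH}. If moreover $g$ is PNP-free, then $\IW(\vphi)$ is the disjoint union of those $SW(g,v)$ that have at least three vertices \cite[Chapter 3]{HM11}. Passing to a positive power does not change $\IW(\vphi)$.

\begin{prop}[Full irreducibility criterion {\cite[Proposition 4.1]{PfII}}]\label{prop:FIC}
A primitive PNP-free train track map whose local Whitehead graphs are all connected represents an ageometric fully irreducible outer automorphism.
\end{prop}

\section{Labeled graphs and a realization criterion}

Throughout this section $W$ is a fixed singularity graph, with vertex set $VW$.

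\subsection{$W$-graphs and $W$-maps}

\begin{df}[$W$-graphs]
A \emph{$W$-graph} is a finite connected graph $\G$ whose vertices are the components of $W$, together with a \emph{label} $\pi(e)\in VW$ for each oriented edge $e$. The label must lie in the component at which $e$ starts. We call $\G$ \emph{full} if every vertex of $W$ is a label.

A path $e_1\cdots e_n$ has \emph{type} $x\to y$, where $x=\pi(e_1)$ is its \emph{initial label} and $y=\pi(\bar e_n)$ is its \emph{terminal label}. We specify a $W$-graph by listing the types of its edges. The path is \emph{admissible} if each pair $\{\pi(\bar e_i),\pi(e_{i+1})\}$ is an edge of $W$. It then \emph{uses} these edges of $W$. Admissible paths are reduced, because $W$ has no loops.
\end{df}

\begin{df}[$W$-maps and slides]
A \emph{$W$-map} is a homotopy equivalence of $W$-graphs that is the identity on vertices and sends each edge to a nontrivial admissible path of the same type. It \emph{uses} the edges of $W$ that these paths use. Let $\mS(\G)$ be the set of $W$-maps $\G\to\G$ that send each edge over itself.

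Suppose $\gamma f$ is admissible in $\G$, where $f$ is an edge and $\gamma$ contains neither $f$ nor $\bar f$. Form $\G'$ by replacing $f$ with an edge of the same type as $\gamma f$, again called $f$. The map $\G'\to\G$ that sends $f$ to $\gamma f$ and fixes the other edges is a $W$-map, called a \emph{slide}.
\end{df}

A $W$-map $g$ sends admissible paths to admissible paths of the same type, and $Dg$ preserves labels. So $W$-maps can be composed, and $\mS(\G)$ is a monoid of train track maps. A composition of $W$-maps between full $W$-graphs uses exactly the edges of $W$ used by its factors.

\begin{df}[Forks]
A \emph{fork} is a pair $(\alpha,\beta)$ of infinite admissible rays leaving a common vertex in different directions. It is \emph{legal} if these directions have different labels. For $g\in\mS(\G)$, the fork $g_\#(\alpha,\beta)$ is obtained from $(g(\alpha),g(\beta))$ by deleting the common initial segment. If this fork is legal, then $g$ \emph{legalizes} $(\alpha,\beta)$.
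\end{df}

We have $(gh)_\#=g_\#h_\#$, and $g_\#$ sends legal forks to legal forks. The set of forks is compact in the topology of agreement on long initial segments. By bounded cancellation each $g_\#$ is continuous.

\subsection{The criterion}

\begin{prop}\label{prop:criterion}
Let $\G$ be a full $W$-graph of rank $r$ with the following properties.
\begin{enumerate}
\item[(a)] The relation ``some element of $\mS(\G)$ sends $e$ over $e'$'' on unoriented edges is strongly connected.
\item[(b)] Each edge of $W$ is used by some element of $\mS(\G)$.
\item[(c)] For some $g\in\mS(\G)$, the direction $Dg(e)$ depends only on $\pi(e)$.
\item[(d)] Each fork is legalized by some element of $\mS(\G)$.
\end{enumerate}
Then there is a $G\in\mS(\G)$ such that, for every $k\in\mS(\G)$, the map $Gk$ represents an ageometric fully irreducible element of $\out$ with ideal Whitehead graph $W$.
\end{prop}

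\begin{proof}
Transition matrices of elements of $\mS(\G)$ have positive diagonal. So by (a) there is a positive $h\in\mS(\G)$. In particular $|h(e)|\ge2$ for all $e$.

We first find a single map legalizing all forks. Let $X$ be the space of forks and let $C$ be a bounded cancellation constant for $h$. Suppose two forks agree to depth $n>C$, meaning that corresponding rays share their first $n$ edges. Then their images under $h_\#$ agree to depth $2n-C>n$. Let $m$ be the number of pairs of paths of length $C+1$. Among any $m+1$ elements of $h^N_\#(X)$, two therefore agree to depth $N$. Hence $X_\infty=\bigcap_N h_\#^N(X)$ has at most $m$ elements. Applying (d) at most $m$ times gives an $h'\in\mS(\G)$ legalizing all of them. The set of forks legalized by $h'$ is open, so it contains one of the nested compact sets $h_\#^N(X)$. Thus $h'h^N$ legalizes every fork.

Consider four properties: being positive, using every edge of $W$, the property in (c), and legalizing every fork. Each persists under composition on either side with elements of $\mS(\G)$. So some $G\in\mS(\G)$ has all four, and then so does each $g=Gk$. We check the hypotheses of Proposition~\ref{prop:FIC} for $g$.

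Suppose $g$ has a PNP. Take $\rho_1,\rho_2$ as in Proposition~\ref{prop:PNP}, with $g^j(\rho_i)=\tau\rho_i$. Since $g$ expands, $\rho_i$ is a subpath of a high iterate of its last edge, so it is admissible. Extend $\rho_1,\rho_2$ to a fork; this is possible because $\G$ is full and $W$ has no isolated vertices. The two initial directions have the same image under $Dg^j$, and hence the same label. The image of the fork under $g^j_\#$ again starts with $\rho_1,\rho_2$, so it is not legal. This contradiction shows that $g$ is PNP-free.

For each $x\in VW$, the map $Dg$ sends all directions labeled $x$ to one fixed direction $d_x$. If $g$ takes a turn with labels $x,y$, then $g^2$ takes $\{d_x,d_y\}$. All taken turns are admissible and $g$ uses every edge of $W$. So $x\mapsto d_x$ is an isomorphism from $W$ to the union of the stable Whitehead graphs.

It remains to show that the local Whitehead graphs are connected. Form $\widehat\G$ by splitting each vertex $v$ into one vertex for each component of $LW(g,v)$. Let $\hat v$ correspond to the component containing the connected graph $SW(g,v)$. Each path $g(e)$ lifts to a path in $\widehat\G$ whose endpoints have the form $\hat v$. Thus $g$ factors as $\G\to\widehat\G\to\G$, where the first map is onto. Since $g$ is a homotopy equivalence, the connected graph $\widehat\G$ has rank at least $r$. It has the same edges as $\G$, so it has no more vertices than $\G$, as required.
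\end{proof}

\subsection{Cores}

\begin{df}[Cores and free directions]
Let $K$ be a nonempty set of oriented edges of a $W$-graph $\G$. A \emph{$K$-path} is an admissible path all of whose oriented edges lie in $K$. We call $K$ \emph{transitive} if for all $e,e'\in K$ there is a $K$-path $e\gamma e'$, with $\gamma$ possibly trivial.

An edge $e\in K$ is \emph{branching} if there are $K$-paths $ee'$ and $ee''$ with $\pi(e')\ne\pi(e'')$. A transitive $K$ is a \emph{core} if every infinite $K$-path contains a branching edge. A direction $f$ is \emph{free} (for $K$) if $f,\bar f\notin K$ and $\pi(f)\in\pi(K)$.
\end{df}

Let $K$ be transitive and let $f$ be free. Any $K$-path extends backward to one with any prescribed initial label in $\pi(K)$. It also extends forward to a $K$-path $w$ with $wf$ admissible: continue to an edge labeled $\pi(f)$ and delete that edge. Call a nontrivial $K$-path $w$ an \emph{$f$-prefix} if it has initial label $\pi(f)$ and $wf$ is admissible. For such a $w$ the slide $f\mapsto wf$ lies in $\mS(\G)$.

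\begin{lem}\label{lem:slides}
Let $K$ be transitive and let $f$ be free.
\begin{enumerate}
\item Every finite $K$-path is a subpath of $g(f)$ for some $g\in\mS(\G)$.
\item Suppose $fe_0$ is admissible, where $e_0\in K$. Then each $e\in K$ is sent over $f$ by some element of $\mS(\G)$. Also, the edge of $W$ used by $fe_0$ is used by some element of $\mS(\G)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), extend the path to an $f$-prefix.

For (2), take a $K$-path from $e_0$ to $e$ and stop at the first occurrence of $e$ or $\bar e$. After replacing $e$ by $\bar e$ if necessary, we have an admissible path $f\gamma e$ in which $\gamma$ avoids $e$ and $\bar e$, and $\gamma e$ is a $K$-path. Let $\G'$ be obtained from $\G$ by changing the initial label of $f$ to $\pi(e)$. Sliding $f$ along $K$-paths gives $W$-maps $s\colon\G'\to\G$ and $s'\colon\G\to\G'$. The slide $t\colon e\mapsto f\gamma e$ maps $\G'$ to itself. Then $sts'\in\mS(\G)$ sends $e$ to a path ending in $f\gamma e$. For $e=e_0$ we may take $\gamma$ trivial, which gives the last assertion.
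\end{proof}

\begin{lem}\label{lem:forks}
Let $K$ be a core, and suppose that every direction with label in $\pi(K)$ is in $K$ or is free. Then every fork with a free initial direction is legalized by some element of $\mS(\G)$.

Consequently, if $K$ is a core and the non-free directions have distinct labels, then $\G$ satisfies (c) and (d) of Proposition~\ref{prop:criterion}.
\end{lem}

\begin{proof}
Suppose a $z$-prefix $w_z$ is chosen for each free direction $z$. Composing the corresponding slides gives a map $\sigma\in\mS(\G)$. It fixes the edges of $K$. The path $\sigma(z)$ begins with $w_zz$ if $z$ is free, and with $z$ otherwise.

Let $(\alpha,\beta)$ be a fork in which $\alpha$ begins with the free direction $f$. We may assume that $\beta$ has initial label $\pi(f)$. For each free $z\ne f$ choose $w_z$ to contain a branching edge. It remains to choose $w_f$. Let $\beta_1$ be the maximal initial $K$-path of $\beta$, possibly trivial. If $\beta_1$ is finite, let $z$ be the next edge of $\beta$. Define an admissible path
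\[
\xi=\begin{cases}
\beta & \text{if $\beta_1$ is infinite,}\\
\beta_1\beta_1\beta_1\cdots & \text{if $z=f$,}\\
\beta_1w_zz & \text{if $z\ne f$ is free,}\\
\beta_1z & \text{if $z$ is not free.}
\end{cases}
\]
In the second case $\beta_1$ is nontrivial because $\beta$ does not begin with $f$. In the fourth case it is nontrivial because $\pi(z)\notin\pi(K)$.

There are an initial segment $\gamma e'$ of $\xi$, with $\gamma$ nontrivial, and a $K$-path $\gamma e''$ with $\pi(e'')\ne\pi(e')$. Indeed, in the first three cases we end $\gamma$ at a branching edge, and in the fourth we take $\gamma=\beta_1$. Choose $w_f$ to begin with $\gamma e''$. Then $\sigma(\alpha)$ begins with $\gamma e''$ and $\sigma(\beta)$ begins with $\gamma e'$. In the second case the latter holds because $\sigma(\beta)$ begins with $\beta_1\gamma$, an initial segment of $\xi$ longer than $\gamma$. So $\sigma$ legalizes the fork.

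Now suppose that the non-free directions have distinct labels. Then the hypothesis of the first part holds, and every fork that is not legal has a free initial direction. This gives (d). For any choice of prefixes, the image of $D\sigma$ consists of non-free directions. This gives (c).
\end{proof}

\section{The Automorphisms}

From now on $r\ge3$. Call $W$ \emph{flexible in rank $r$} if some full $W$-graph of rank $r$ satisfies (a)--(d) and has a core with a free direction on a nonseparating edge. By Proposition~\ref{prop:criterion}, such a $W$ is the ideal Whitehead graph of an ageometric fully irreducible in $\out$.

\subsection{The general construction}

\begin{prop}\label{prop:general}
A singularity graph $W$ is flexible in rank $r$ in each of the following cases.
\begin{enumerate}
\item[(i)] $\kappa(W)=2r-3$ and $W$ contains two vertex-disjoint paths of length two.
\item[(ii)] $\kappa(W)=2r-3$ and $W$ contains a $4$-cycle.
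\item[(iii)] $\kappa(W)\le2r-4$.
\end{enumerate}
\end{prop}

\begin{proof}
We build a set $K$ of oriented edges that is closed under reversal.

\emph{The seed.} In case (i) let the paths be $xyz$ and $x'y'z'$, and start with
\[
a\colon x\to z,\qquad a'\colon x'\to z',\qquad c\colon y\to y'.
\]
The paths $c\,a'^{\pm1}\,\bar c\,a^{\pm1}c$ are admissible. In case (ii) let the cycle be $xyzy'$, and start with $a\colon x\to z$ and $c\colon y\to y'$. In case (iii) take any path $xyz$ in $W$, and start with $a\colon x\to z$ and $c\colon y\to y$. In these two cases all paths $a^{\pm1}c^{\pm1}a^{\pm1}$ are admissible. So in every case the seed is transitive and $\bar c$ is branching.

\emph{Growing the seed.} Call a vertex of $W$ \emph{vacant} if it is not yet a label. As long as some edge $uv$ of $W$ has two vacant endpoints, choose an edge $p\to q$ of $K$ other than $c^{\pm1}$ and replace it by two edges $p\to u$ and $v\to q$. Their concatenation is admissible of type $p\to q$, so $K$ remains transitive.

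After this, every vacant vertex has a neighbor that is a label. As long as there are two vacant vertices $u,v$, add an edge $u\to v$. In either orientation it can be preceded and followed by older edges of $K$, so $K$ remains transitive. At the end there is at most one vacant vertex $b$. The labels on $K$ are distinct, except that $\pi(c)=\pi(\bar c)$ in case (iii).

The set $K$ is a core. To see this, suppose an infinite $K$-path has no branching edge. In case (iii) both $c$ and $\bar c$ are branching, so the path avoids them. In every case, then, each edge of the path has a unique continuation in $K$. By transitivity the path contains all of $K$, including the branching edge $\bar c$. This is a contradiction.

\emph{The graph.} Let $W$ have $m$ components and put $\delta=2r-2-\kappa(W)$. A $W$-graph of rank $r$ has $2(r-1+m)=\#VW+\delta$ directions. We have $\#K\le\#VW$ in cases (i) and (ii), where $\delta=1$. We have $\#K\le\#VW+1$ in case (iii), where $\delta\ge2$. So we obtain a $W$-graph $\G$ of rank $r$ by adding $n\ge1$ further edges $f_1,\dots,f_n$. Give them labels in $\pi(K)$, except that $f_1$ has terminal label $b$ if $b$ exists. Let $f_1$ have initial label $y$. The edges of $K$ form a connected subgraph containing all the vertices. So $\G$ is connected and full, and each $f_j$ is free and nonseparating.

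\emph{Conditions (a) and (b).} Each $f_j$ can be followed admissibly by an edge of $K$. By Lemma~\ref{lem:slides}, each $f_j$ can be sent over each edge of $K$ and conversely. This gives (a). An edge of $W$ not containing $b$ is used by a $K$-path $ee'$. An edge containing $b$ is used by a path $f_1e_0$ with $e_0\in K$. So the same lemma gives (b).

\emph{Conditions (c) and (d).} In cases (i) and (ii) these follow from Lemma~\ref{lem:forks}. In case (iii) the only non-free directions sharing a label are $c$ and $\bar c$. Both have type $y\to y$, so there is an admissible path $f_1\gamma c$ in which $\gamma$ avoids $c$ and $\bar c$. The slide $\tau\colon c\mapsto f_1\gamma c$ lies in $\mS(\G)$. The map $D\tau$ sends $c$ to $f_1$ and fixes every other direction. So $\tau_\#$ converts a fork with initial directions $c,\bar c$ into one with a free initial direction, and (d) follows from Lemma~\ref{lem:forks}. For (c), form $\sigma$ as in the proof of that lemma, with $w_z$ beginning with $\bar c$ whenever $\pi(z)=y$. The image of $D(\sigma\tau)$ then contains just one direction with each label.
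\end{proof}

\subsection{The remaining graphs}

\begin{lem}\label{lem:graphs}
Let $W$ be a singularity graph with $\kappa(W)=2r-3$ that contains neither a $4$-cycle nor two vertex-disjoint paths of length two. Then $W$ is a windmill, the pentagon, or the bull.
\end{lem}

\begin{proof}
Each component contains a path of length two. So $W$ is connected and has $2r-1\ge5$ vertices. It is a windmill if, for some vertex $o$, the graph $W-o$ has maximum degree at most one. Let $v_1\cdots v_n$ be a longest simple path, so that $3\le n\le5$. Call the other vertices \emph{outer}. No outer vertex is adjacent to $v_1$ or $v_n$.

If $n=3$, then $W$ is a star. If $n=4$, we may assume that some outer vertex is adjacent to $v_2$. By maximality every such vertex is a leaf, and so is $v_1$. An outer neighbor of $v_3$ would give two disjoint paths of length two. So $v_3v_4$ is the only edge of $W-v_2$.

Let $n=5$. There are no two disjoint paths of length two, so $v_2$ and $v_4$ have no outer neighbors, and the outer vertices span a graph of maximum degree at most one. Hence $W$ is a windmill with center $v_3$, unless an edge joins $\{v_1,v_2\}$ to $\{v_4,v_5\}$. Suppose there is such an edge. Then these four vertices span a path of length two. The remaining vertices span a connected graph and are odd in number, so $v_3$ is the only one. As there is no $4$-cycle, the edge is $v_1v_5$ or $v_2v_4$, giving the pentagon or the bull. Adding any edge to either graph creates a $4$-cycle.
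\end{proof}

A windmill with $2r-1$ vertices has $\ell+2s+2t=2r-2$, so $\ell$ is even.

\begin{prop}\label{prop:windmills}
A windmill with $2r-1$ vertices that is not exceptional is flexible in rank $r$.
\end{prop}

\begin{proof}
Let $o=q_0$ be the center. Let $p_iq_i$, for $1\le i\le k=s+t$, be the edges of $W-o$, named so that $p_i$ is adjacent to $o$. All our $W$-graphs are roses containing the edges $e_i\colon q_{i-1}\to p_i$. The paths $e_ie_{i+1}$ and $e_ie_1$ are admissible, and use $p_iq_i$ and $p_io$ respectively.

In each case below $K$ is transitive. Every infinite $K$-path contains $e_1$ or $\bar e_1$, and that edge is branching. Moreover $f$ is free and all other directions have distinct labels. So (c) and (d) hold by Lemma~\ref{lem:forks}, and we only need to check (a) and (b).

\emph{Case $\ell=2$, $t=0$.} Here $k=r-2\ge1$. Call the two leaves adjacent to $o$ by the names $p_{k+1}$ and $b$. Take the edges $e_1,\dots,e_{k+1}$ and $f\colon o\to b$, with $K=\{e_1,\dots,e_{k+1}\}$. The path $fe_1$ uses $bo$, and $K$-paths use all other edges of $W$. Lemma~\ref{lem:slides} gives (a) and (b).

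\emph{Case $\ell=0$, $t=0$.} Here $k=r-1\ge2$. Take the edges $e_1,\dots,e_k$ and $f\colon p_1\to q_k$, with $K=\{\bar e_1,\dots,\bar e_k\}$. The path $f\bar e_k$ uses $q_kp_k$, and $K$-paths use all other edges of $W$. Again Lemma~\ref{lem:slides} gives (a) and (b).

\emph{Case $\ell=0$, $t\ge1$.} Here $k=r-1\ge2$, and we may assume that $q_1$ is adjacent to $o$. Take the edges $e_1,\dots,e_k$ and $f\colon o\to q_k$, with $K=\{e_1,\dots,e_k\}$. The set $K'=\{f,\bar e_k,\dots,\bar e_2\}$ is also transitive, since $f\bar e_k\cdots\bar e_2f$ is admissible. The direction $e_1$ is free for $K'$ and $e_1f$ is admissible. So Lemma~\ref{lem:slides} applied to $K'$ gives (a). Part (1) of that lemma, applied to both $K$ and $K'$, gives (b) for all the edges $p_io$ and $p_iq_i$. Finally, if $q_jo$ is an edge of $W$, it is used by the slide $e_1\mapsto f\bar e_k\cdots\bar e_{j+1}e_1$, which lies in $\mS(\G)$. For $j=k$ this slide is $e_1\mapsto fe_1$.
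\end{proof}

For the pentagon we give an explicit example; compare \cite{PfIII}.

\begin{lem}\label{lem:pentagon}
The map $g\colon x\mapsto y,\ y\mapsto z,\ z\mapsto\bar y\bar x$ of the $3$-petaled rose represents an ageometric fully irreducible whose ideal Whitehead graph is the pentagon.
\end{lem}

\begin{proof}
The map $Dg$ cyclically permutes $x,y,z,\bar y,\bar z$ and sends $\bar x$ to $\bar y$. The only turn taken by $g$ is $\{y,\bar x\}$. Its images are the five pairs of consecutive directions in this cycle. So $g$ is a train track map, its local Whitehead graph is connected, and its stable Whitehead graph is the pentagon. Its transition graph is strongly connected with cycles of lengths $2$ and $3$, so $g$ is primitive.

Suppose $g$ has a PNP. Extend $\rho_1,\rho_2$ of Proposition~\ref{prop:PNP} to legal rays, and repeatedly apply $g$ and delete the common initial segment. Every resulting pair must begin with the unique nondegenerate illegal turn $\{\bar x,z\}$. The pair $(\bar x\alpha,z\beta)$ is followed by $(\bar x\,g(\beta),g(\alpha))$. So $\alpha$ always begins with $y$. Applying this to the next pair shows that $\beta$ always begins with $x$. Thus the $n$th pair has the form $(\bar xyP_n,zxQ_n)$, with
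\[
P_{n+1}=g(Q_n),\qquad xQ_{n+1}=g(P_n).
\]
The second equation forces $P_n$ to begin with $\bar z$ and $Q_{n+1}$ to begin with $y$, for all $n$. By the first equation $P_{n+2}$ then begins with $z$, a contradiction. Proposition~\ref{prop:FIC} finishes the proof.
\end{proof}

\section{The Obstructions}\label{s:obstructions}

\subsection{Decomposition into moves}

Suppose $W$ is connected with $2r-1$ vertices. A full $W$-graph of rank $r$ is then a rose in which exactly one label occurs twice. The next lemma is essentially Pfaff's ideal decomposition \cite{PfI}. We prove the form that we need.

\begin{lem}\label{lem:decomp}
There is an $R=R(r)\ge1$ with the following property. Let $\vphi\in\out$ be an ageometric fully irreducible with $\IW(\vphi)\cong W$. Then $\vphi^R$ is represented, for some marking, by a $W$-map
\[
g\colon\G_n\to\G_{n-1}\to\dots\to\G_0=\G_n
\]
that uses every edge of $W$. Here each $\G_j$ is full and each arrow is a slide $f\mapsto fe$ along a single edge $e$.
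\end{lem}

\begin{proof}
Take a PNP-free train track representative $h\colon\Delta\to\Delta$ of a bounded power of $\vphi$. It has a fixed vertex $v$ with $SW(h,v)=W$. After a further bounded power the periodic directions at $v$ are fixed. Label each direction at $v$ by the fixed direction to which it is eventually mapped.

A \emph{return path} is a nontrivial legal path from $v$ to $v$ that does not meet $v$ in between. We claim that the return paths, up to orientation, form a basis of $\pi_1(\Delta,v)$, and that all their turns lie in the local Whitehead graphs. Turns at valence two vertices are taken, so we may ignore those vertices. The claim is clear if $\Delta$ is then a rose.

Otherwise, by an Euler characteristic count, $v$ has valence $2r-1$ and there is one other vertex $v'$, of valence three. Since $h$ is not an immersion, there is an illegal turn at $v'$. The other two turns at $v'$ are taken, because $LW(h,v')$ is connected. If three edges join $v'$ to $v$, there are exactly two return paths through $v'$ and the claim follows. It also follows if there is a loop at $v'$ whose two ends form the illegal turn; there is then exactly one return path through $v'$. In the remaining configuration, a legal path from $v$ to $v'$ circles the loop at $v'$ forever. This is impossible, since high iterates of a loop edge at $v$ are legal loops at $v$ that cross every edge. This proves the claim.

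The map $h$ sends return paths to concatenations of return paths. So it induces a representative $g$ on a rose $\G$ with one edge for each return path. With the labels inherited from $v$, the rose is full and $g$ is a $W$-map. A high power of $g$ uses every edge of $W$, and hence so does $g$.

Now consider any $W$-map $k\colon\G'\to\G$ with $\G'$ full. An immersion that is a homotopy equivalence of graphs without valence one vertices is a homeomorphism. So either $k$ is an isomorphism, or $k(e)$ and $k(f)$ end in the same edge, where $e,f$ are the two oriented edges with equal terminal labels. In the latter case one of these paths is a terminal segment of the other. Indeed, otherwise folding their maximal common terminal segments would give an immersion, and hence a homeomorphism, from a graph with a trivalent vertex to the rose $\G$. In particular $e\ne\bar f$, since a reduced path differs from its reverse.

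Say $k(f)=\gamma\,k(e)$. The path $\gamma$ is nontrivial because $k$ is $\pi_1$-injective. Replace $f$ by an edge of the same type as $\gamma$. This gives a full $W$-graph $\G''$, and $k$ factors as the slide $\G'\to\G''$, $f\mapsto fe$, followed by a $W$-map of smaller total length. Induction completes the proof.
\end{proof}

Read the sequence $\G_0,\G_1,\dots$ periodically and call it a \emph{circuit}. Its terms are \emph{states}. After a slide the repeated label lies on two different edges. So a state consists of two edges $u\to c$ and $u'\to c$, with $u,u',c$ distinct, together with edges pairing off the other vertices of $W$. We call $c$ the \emph{cusp}.

A \emph{move} from one state to the next has the following form. Choose $b\in\{u,u'\}$ and a neighbor $d\ne b$ of $c$ in $W$. Let $d\to c_1$ be the edge with initial label $d$. Then
\[
\text{replace the edge } b\to c\ \text{ by an edge } b\to c_1 .
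\]
The new cusp is $c_1$, the new pair $\{u,u'\}$ is $\{b,d\}$, and the move uses the edge $cd$ of $W$. A circuit uses every edge of $W$. Since $g$ is primitive, every edge of a state is eventually replaced.

\subsection{Windmills}

\begin{prop}\label{prop:nowindmill}
An exceptional windmill with $2r-1$ vertices admits no circuit.
\end{prop}

\begin{proof}
Let $W=W(\ell,s,t)$ have center $o$, with $\ell\ge2$, and suppose it admits a circuit. We show that $\ell=2$ and $t=0$. Call $o$ and the $\ell$ leaves adjacent to it \emph{terminals}. Every other vertex lies on exactly one edge of $W-o$.

For each state form a multigraph $H$ on $VW$. Its edges are those of $W-o$, together with the edges of the state, each joining its two labels. Three \emph{arms} leave the cusp $c$ in $H$. The two \emph{backward} arms start along the state edges to $u$ and $u'$. The \emph{forward} arm starts along the edge of $W-o$ at $c$, and is trivial if $c$ is a terminal. Each arm alternates between the two kinds of edges until it reaches a terminal or returns to $c$. The arms cover the component $Z$ of $H$ that contains $c$. So $Z$ contains at most three terminals. If it contains three, then $Z$ is a tree and they are the ends of the three arms.

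Call a move \emph{inner} if it uses an edge of $W-o$. An inner move either leaves the state unchanged or advances the cusp two steps along the forward arm. It preserves the vertex set of $Z$, and it preserves which terminals end forward and backward arms. Every other move has $d=o$ or $c=o$. For a given move, let $H_0$ be $H$ with the edge $b\to c$ deleted.

\emph{Case 1: some move has $d=o$.} After any such move $o$ ends a backward arm, and in particular $c\ne o$. So this holds in every state. Then each move has $c,d\in Z$, and the vertex set of $Z$ cannot grow. By periodicity it is constant. It equals $VW$, because every edge of $W$ is used. Hence $\ell=2$ and $Z$ is always a tree. In a given state, let $x$ be its forward end and let $o,x'$ be its backward ends.

Consider a move with $d=o$. If $b$ were on the arm ending at $o$, then $H_0$ would separate $b$ and $o$ from $x$ and $x'$, and $Z$ would shrink. So $b$ is on the arm ending at $x'$. The component of $o$ in $H_0$ is then a path from $o$ to $x$, and the new forward arm again ends at $x$. Thus the forward end is $x$ in every state. The cusp is therefore never $x'$ or $o$, and the edge $x'o$ is never used. This is a contradiction.

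\emph{Case 2: no move has $d=o$.} Then some move has $c=o$. From any state, a sequence of inner moves leads to a state with $c=o$. So the forward arm ends at $o$ in every state.

Consider a move with $c=o$, and let $P$ be the component of $o$ in $H_0$, which is a path. The new forward arm ends at $o$. So the edge $d\to c_1$ lies on $P$ and points toward $o$. Hence the vertex set of $Z$ is constant and contains the endpoints of all used edges. As before it equals $VW$, so $\ell=2$ and $Z$ is always a tree.

Orient $Z$ toward $o$. This partitions $VW$ into heads and tails of state edges. Both kinds of move preserve the partition, and each move uses an edge from a head $c$ to a tail $d$. Therefore $W$ is bipartite, and $t=0$.
\end{proof}

\subsection{The bull}

When $r=3$, a state is determined by $(c;u,u')$. It has one further edge, which we call the \emph{third edge}.

\begin{lem}\label{lem:five}
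Let $W$ be a connected nonbipartite graph with five vertices. In every state of a circuit, the cusp is adjacent in $W$ to both labels of the third edge.
\end{lem}

\begin{proof}
Suppose the cusp $c$ is not adjacent to a label $y$ of the third edge, and put $Y=\{c,y\}$. Then the cusp lies in $Y$, and all three edges can be oriented to run from $VW\setminus Y$ to $Y$. Since $Y$ spans no edge of $W$, any move has $d\notin Y$ and preserves these two properties. So every used edge joins $Y$ to its complement, and $W$ is bipartite.
\end{proof}

\begin{prop}\label{prop:nobull}
The bull admits no circuit.
\end{prop}

\begin{proof}
Let the triangle be $opp'$ and let the pendant edges be $pq$ and $p'q'$. By Lemma~\ref{lem:five}, every state of a circuit has one of the forms
\[
(o;q,q'),\qquad (p;q',\ast),\qquad (p';q,\ast).
\]
Some move uses $pp'$, and by symmetry we may assume it has $d=p'$. The resulting state has $p'\in\{u,u'\}$, so it is $S=(p;q',p')$. Put $S_0=(o;q,q')$ and $S'=(p';q,p)$.

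Only two moves from $S$ lead to permitted states. They are $(b,d)=(q',p')$, which returns to $S$, and $(b,d)=(q',q)$, which leads to $S_0$. The moves from $S'$ are symmetric. From $S_0$ the permitted moves are $(b,d)=(q',p')$, leading to $S$, and $(b,d)=(q,p)$, leading to $S'$. In all these moves $b$ is a leaf. So the state edge with labels $p,p'$ is never replaced, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An ageometric fully irreducible has $\kappa(\IW(\vphi))\le2r-3$. If equality holds, then $\IW(\vphi)$ is not exceptional, by Lemma~\ref{lem:decomp} and Propositions~\ref{prop:nowindmill} and~\ref{prop:nobull}.

Conversely, let $W$ satisfy (1) or (2). By Proposition~\ref{prop:general}, Lemma~\ref{lem:graphs}, and Proposition~\ref{prop:windmills}, either $W$ is flexible in rank $r$, or $r=3$ and $W$ is the pentagon. Apply Proposition~\ref{prop:criterion} in the first case and Lemma~\ref{lem:pentagon} in the second.
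\end{proof}

\subsection{Parageometric fully irreducibles}

Let $\vphi$ be parageometric and let $T$ be its attracting $\mathbb R$-tree, with metric completion $\overline T$. The action of $F_r$ on $T$ is free and has dense orbits. We use the following known facts.
\begin{enumerate}
\item[(T1)] The components of $\IW(\vphi)$ correspond to the orbits of branch points of $T$. The vertices of the component $W_P$ are the directions at $P$. Its edges are the pairs of directions crossed by a leaf of the attracting lamination, realized as a line in $T$ \cite[Chapter 3]{HM11}.
\item[(T2)] The tree $T$ is geometric \cite{GL95,HM07}. So, given a basis $X$, every sufficiently large finite subtree $D\subset T$ has the following property. For each $P\in T$, the set $L_P=\{a\in F_r: P\in aD\}$ spans a connected subgraph of the Cayley tree of $X$.
\item[(T3)] The Levitt--Lustig map $\mathcal Q\colon\partial F_r\to\overline T\cup\partial T$ sends every end of $L_P$ to $P$ \cite{CHL}.
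\item[(T4)] The sum of $\max\{0,\#\mathcal Q^{-1}(P)-2\}$ over the orbits of points $P\in\overline T$ equals $\kappa(\IW(\vphi^{-1}))$ \cite{CH12}. This is at most $2r-3$, since the inverse of a parageometric fully irreducible is ageometric \cite{Gui,HM07}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:para}]
Choose $D$ as in (T2) containing a nondegenerate segment $I$ of a leaf. Let $P$ be a branch point. We claim that the number of ends of $L_P$ is at least the number $\#EW_P$ of edges of $W_P$.

The action is free. So for all $a$ outside a finite subset $B\subset L_P$, the point $a^{-1}P$ has valence two in $D$ and in every tree $D\cap xD$, $x\in X^{\pm1}$, that contains it. For such an $a$, let $\epsilon(a)$ be the pair of directions of $aD$ at $P$. If $a$ and $ax$ both lie in $L_P\setminus B$, then $aD\cap axD$ has two directions at $P$, so $\epsilon(a)=\epsilon(ax)$. Thus $\epsilon$ is constant on each of the finitely many components of $L_P\setminus B$.

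It suffices to show that each edge $\epsilon_0$ of $W_P$ equals $\epsilon(a)$ for infinitely many $a$. Some power of $\vphi$ induces an expanding homothety $h$ of $T$ that sends leaves to leaves and preserves the $F_r$-orbit of $\epsilon_0$. Leaves are quasiperiodic \cite{BFH}. So the number of translates of $\epsilon_0$ crossed by the leaf segment $h^n(I)$ tends to infinity with $n$. Applying $h^{-n}$ shows that $I$ crosses infinitely many translates of $\epsilon_0$. This proves the claim.

Summing over the orbits of branch points and using (T3) and (T4), we obtain
\[
\sum_P(\#EW_P-2)\le 2r-3<2r-2=\sum_P(\#VW_P-2).\qedhere
\]
\end{proof}

\section{Counting}

The free factor graph is hyperbolic, and each fully irreducible $\eta$ acts on it loxodromically and weakly properly discontinuously \cite{BF14}. The latter means that, given a vertex $x$ and $C\ge0$, there is an $n=n(C)\ge1$ such that the set
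\[
\Omega(C)=\{\theta\in\out : d(x,\theta x)\le C,\ d(\eta^nx,\theta\eta^nx)\le C\}
\]
is finite.

\begin{lem}\label{lem:WPD}
Let $\eta\in\out$ be fully irreducible and let $H$ be the stabilizer of a vertex $x$ of the free factor graph. There are $N,M\ge1$ such that no conjugacy class contains more than $M$ elements of $\eta^NH$.
\end{lem}

\begin{proof}
The points $x_j=\eta^jx$ form a quasigeodesic, with endpoints $\xi^\pm$. The constants $C_1,C_2,D$ below do not depend on $N$.

By hyperbolicity there is a $C_1$ with the following property. If $\sigma\in H$ and the Gromov product $(\xi^-|\sigma\xi^+)_x$ is large enough in terms of $n$, then $d(\sigma x_n,x_{-n})\le C_1$. For $n=n(2C_1)$, any two such elements $\sigma,\sigma'$ satisfy $\sigma^{-1}\sigma'\in\Omega(2C_1)$. So there is a $D$ such that $(\xi^-|\sigma\xi^+)_x\le D$ for all but finitely many $\sigma\in H$. We may discard the exceptions.

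For the remaining $\vphi=\eta^N\sigma$ we have $\vphi x_0=x_N$. So the translates of the segment $(x_0,\dots,x_N)$ by the powers of $\vphi$ concatenate to a $\vphi$-invariant sequence $A_\vphi$. The Gromov products at the junctions equal $(x_{-N}|\sigma x_N)_x$, which is uniformly bounded. Hence for large $N$ the sequence $A_\vphi$ is a quasigeodesic, with constants independent of $N$ and $\sigma$.

Suppose $\theta\vphi'\theta^{-1}=\vphi$ for two such elements. Then $\theta A_{\vphi'}$ and $A_\vphi$ have the same ordered pair of endpoints, so they fellow travel uniformly. Replace $\theta$ by a suitable $\vphi^j\theta$. Then $(\theta x_0,\dots,\theta x_N)$ fellow travels $(x_0,\dots,x_N)$ in the same direction, for a length that tends to infinity with $N$. The distance $d(x_i,x_{i+n})$ does not depend on $i$. So there is a $C_2$ such that, once $N$ is large enough, $\eta^{-i}\theta\eta^{i'}\in\Omega(C_2)$ for some $0\le i,i'\le N$. Fix such an $N$. Then $\theta$ lies in a finite set independent of $\vphi$ and $\vphi'$. This bounds the number of possible $\vphi'$ for each $\vphi$.
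\end{proof}

\begin{prop}\label{prop:lower}
If $W$ is flexible in rank $r$, then $\mathfrak N_{r,W}(L)\ge c^{e^L}$ for some $c>1$ and all large $L$.
\end{prop}

\begin{proof}
Take $\G$, a core $K$, and a free direction $f$ as in the definition of flexibility, and fix a marking. Let $G$ be given by Proposition~\ref{prop:criterion} and let $\eta$ be its outer class. The set $K$ is transitive and has a branching edge. So there is a $\beta>1$ such that, for large $n$, there are at least $\beta^n$ different $f$-prefixes $w$ with $|w|\le n$. Let $\sigma_w$ be the slide $f\mapsto wf$.

Let $B$ be the fundamental group of $\G-f$, based at the initial vertex of $f$. We can write $F_r=B*\langle t\rangle$ so that $\sigma_w$ fixes $B$ and sends $t$ to $wt$. The group $B$ is nonabelian and so has trivial centralizer. Hence distinct $w$ give distinct outer classes, all stabilizing the conjugacy class of $B$.

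Take $N$ and $M$ from Lemma~\ref{lem:WPD}. The maps $G^N\sigma_w$ with $|w|\le n$ represent at least $\beta^n/M$ conjugacy classes. By Proposition~\ref{prop:criterion} these classes are ageometric and fully irreducible, with ideal Whitehead graph $W$. Their stretch factors are at most $C(n+1)$, where $C=\max_e|G^N(e)|$. Now take $n=\lfloor e^L/C\rfloor-1$.
\end{proof}

\begin{prop}\label{prop:pentagoncount}
If $W$ is the pentagon, then $\mathfrak N_{3,W}(L)\le e^{CL}$ for some $C$ and all $L\ge1$.
\end{prop}

\begin{proof}
Let $\vphi$ be counted by $\mathfrak N_{3,W}(L)$, and take a circuit for $\vphi^R$ as in Lemma~\ref{lem:decomp}. By Lemma~\ref{lem:five}, the two neighbors of the cusp are the labels of the third edge. So every move slides an edge along the third edge. It follows that two consecutive moves, the first of which lengthens $f$, slide along the two edges other than $f$.

Give $\G_0$ the eigenmetric, and measure the edges of later states as paths in $\G_0$. The total length $S$ is multiplied by $\lambda(\vphi)^R\le e^{RL}$ in one period. Divide the circuit into \emph{runs}, that is, maximal blocks of moves that lengthen the same edge. After a cyclic shift, a period consists of runs with $k_1,\dots,k_m$ moves.

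When a run begins, its edge $f$ is the one along which the previous move slid. So $f$ is shorter than the edge just lengthened, and the two edges other than $f$ have total length at least $S/2$. Thus a run with $k$ moves multiplies $S$ by at least $1+\lfloor k/2\rfloor/2\ge k/4$. Also, two consecutive runs multiply $S$ by at least $3/2$. Hence, for a constant $C_1$,
\[
m\le C_1L\qquad\text{and}\qquad k_1\cdots k_m\le 4^me^{RL}\le e^{C_1L}.
\]
For each $m$, the number of such tuples is at most $e^{2C_1L}\bigl(\sum_k k^{-2}\bigr)^m$.

By Lemma~\ref{lem:five} a state is determined by its cusp $c\in\mathbb Z/5$, and the only permitted moves are $(b,d)=(c+2,c+1)$ and $(c-2,c-1)$. These lengthen different edges. So the circuit is determined by its first state, its first move, and $k_1,\dots,k_m$. This leaves exponentially many possible conjugacy classes for $\vphi^R$.

Finally, two $R$th roots of a fully irreducible differ by an element of the kernel of the expansion factor homomorphism on the stabilizer of its attracting lamination. This kernel is finite \cite{BFH}, and finite subgroups of $\textup{Out}(F_3)$ have bounded order. So each class of $\vphi^R$ arises from boundedly many classes of $\vphi$.
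\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The upper bound $a^{b^L}$ holds for the number of all conjugacy classes of fully irreducibles with $\log\lambda\le L$ \cite[Theorem 1.1]{KP}. As in the proof of Theorem~\ref{thm:main}, the graph $W$ is flexible in rank $r$ unless it is the pentagon and $r=3$. Apply Propositions~\ref{prop:lower} and~\ref{prop:pentagoncount}.
\end{proof}

\section{Questions}

\begin{qst}
Let $r\ge3$.
\begin{enumerate}
\item Which singularity graphs with $\kappa=2r-2$ and more vertices than edges occur for parageometric elements of $\out$? In particular, which trees on $2r$ vertices occur?
\item Which pairs of graphs occur as $(\IW(\vphi),\IW(\vphi^{-1}))$?
\item Is there a graph $W$ that accounts for asymptotically all conjugacy classes of fully irreducibles with $\log\lambda\le L$, as $L\to\infty$?
\end{enumerate}
\end{qst}

\begin{thebibliography}{KMPT22}

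\bibitem[AKP19]{AKP} Y. Algom-Kfir, I. Kapovich, and C. Pfaff, \emph{Stable strata of geodesics in outer space}, Int. Math. Res. Not. IMRN (2019).

\bibitem[BF94]{BF94} M. Bestvina and M. Feighn, \emph{Outer limits}, preprint.

\bibitem[BF14]{BF14} M. Bestvina and M. Feighn, \emph{Hyperbolicity of the complex of free factors}, Adv. Math. 256 (2014).

\bibitem[BFH97]{BFH} M. Bestvina, M. Feighn, and M. Handel, \emph{Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. 7 (1997).

\bibitem[BH92]{BH92} M. Bestvina and M. Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. 135 (1992).

\bibitem[CH12]{CH12} T. Coulbois and A. Hilion, \emph{Botany of irreducible automorphisms of free groups}, Pacific J. Math. 256 (2012).

\bibitem[CHL09]{CHL} T. Coulbois, A. Hilion, and M. Lustig, \emph{$\mathbb R$-trees, dual laminations and compact systems of partial isometries}, Math. Proc. Cambridge Philos. Soc. 147 (2009).

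\bibitem[CL15a]{CLa} T. Coulbois and M. Lustig, \emph{Long turns, INP's and indices for free group automorphisms}, Illinois J. Math. 59 (2015).

\bibitem[CL15b]{CLb} T. Coulbois and M. Lustig, \emph{Index realization for automorphisms of free groups}, Illinois J. Math. 59 (2015).

\bibitem[Coo87]{Coo} D. Cooper, \emph{Automorphisms of free groups have finitely generated fixed point sets}, J. Algebra 111 (1987).

\bibitem[EM11]{EM11} A. Eskin and M. Mirzakhani, \emph{Counting closed geodesics in moduli space}, J. Mod. Dyn. 5 (2011).

\bibitem[EMR19]{EMR} A. Eskin, M. Mirzakhani, and K. Rafi, \emph{Counting closed geodesics in strata}, Invent. Math. 215 (2019).

\bibitem[FH11]{FH11} M. Feighn and M. Handel, \emph{The recognition theorem for $\mathrm{Out}(F_n)$}, Groups Geom. Dyn. 5 (2011).

\bibitem[GJLL98]{GJLL} D. Gaboriau, A. Jaeger, G. Levitt, and M. Lustig, \emph{An index for counting fixed points of automorphisms of free groups}, Duke Math. J. 93 (1998).

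\bibitem[GL95]{GL95} D. Gaboriau and G. Levitt, \emph{The rank of actions on $\mathbb R$-trees}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).

\bibitem[Gui05]{Gui} V. Guirardel, \emph{C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem[HK18]{HK} M. Hull and I. Kapovich, \emph{Counting conjugacy classes in $\mathrm{Out}(F_N)$}, Bull. Aust. Math. Soc. 97 (2018); arXiv:1707.07095.

\bibitem[HM07]{HM07} M. Handel and L. Mosher, \emph{Parageometric outer automorphisms of free groups}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[HM11]{HM11} M. Handel and L. Mosher, \emph{Axes in outer space}, Mem. Amer. Math. Soc. 213 (2011), no. 1004.

\bibitem[KMPT22]{KMPT} I. Kapovich, J. Maher, C. Pfaff, and S. J. Taylor, \emph{Random outer automorphisms of free groups: attracting trees and their singularity structures}, Trans. Amer. Math. Soc. 375 (2022).

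\bibitem[KP18]{KP} I. Kapovich and C. Pfaff, \emph{Counting conjugacy classes of fully irreducibles: double exponential growth}, arXiv:1801.07471.

\bibitem[MP16]{MP16} L. Mosher and C. Pfaff, \emph{Lone axes in outer space}, Algebr. Geom. Topol. 16 (2016).

\bibitem[MS93]{MS93} H. Masur and J. Smillie, \emph{Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms}, Comment. Math. Helv. 68 (1993).

\bibitem[PfI]{PfI} C. Pfaff, \emph{Ideal Whitehead graphs in $\mathrm{Out}(F_r)$ I: some unachieved graphs}, New York J. Math. 21 (2015).

\bibitem[PfII]{PfII} C. Pfaff, \emph{Ideal Whitehead graphs in $\mathrm{Out}(F_r)$ II: the complete graph in each rank}, J. Homotopy Relat. Struct. 10 (2015).

\bibitem[PfIII]{PfIII} C. Pfaff, \emph{Ideal Whitehead graphs in $\mathrm{Out}(F_r)$ III: achieved graphs in rank 3}, J. Topol. Anal. 8 (2016).

\bibitem[PfIV]{PfIV} C. Pfaff, \emph{Ideal Whitehead graphs in $\mathrm{Out}(F_r)$ IV: building ideal Whitehead graphs in higher ranks and ideal Whitehead graphs with cut vertices}, preprint.

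\end{thebibliography}

\end{document}
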